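# The $p$-adic exponents of direct images, and Dwork's index conjecture for equations of geometric origin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a $p$-adic local monodromy theorem for direct images of algebraic connections. It requires no Frobenius structure, no solvability and no assumption on the reduction. It implies that the $p$-adic exponents of a Gauss–Manin connection twisted by $e^f\prod g_i^{\alpha_i}$ lie, on every annulus, in $\mathbb Q+\sum\mathbb Q\alpha_i$. We deduce Dwork's index conjecture, at every prime, for all equations over $\overline{\mathbb Q}$ of geometric origin, allowing irregular singularities and irrational exponents.

## Introduction

In 1968 Dwork conjectured that a differential operator with polynomial coefficients has finite dimensional cokernel on the analytic functions of a $p$-adic open disc (cf. the introduction of [CM3]). This fails for $x\frac d{dx}-a$ when $a$ is a suitable $p$-adic Liouville number. The work of Robba, Christol–Mebkhout [CM2], [CM3] and Poineau–Pulita [NP-V] shows that there is no other obstruction. On an annulus at the boundary of the disc, the equation has a largest summand with maximal radii of convergence, called its *Robba part*. This summand has *exponents* in $\mathbb Z_p$, and the index exists when neither they nor their differences are Liouville.

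One expects this condition to hold whenever the coefficients are algebraic numbers. The difficulty is that the exponents are defined by a limiting process, and there is no indicial equation for them. The usual way to control them is a Frobenius structure. This is also the hypothesis of the $p$-adic local monodromy theorem (cf. [Ke1]) and of Pulita's version of it for difference equations [Pu]. But a Frobenius structure forces solvability and rational exponents, so it is absent from many classical equations.

We prove the expected statement for all equations that come from geometry. Fix a prime $p$ and an embedding of $k=\overline{\mathbb Q}$ into $\mathbb C_p$.

**Theorem 1** (cf. Thm. 6.1). *Let $X\to S$ be a morphism from a smooth quasi-projective $k$-variety to a smooth curve. Let $f\in\mathcal O(X)$, $g_1,\dots,g_n\in\mathcal O(X)^\times$ and $\alpha_1,\dots,\alpha_n\in k$. On a dense open subset of $S$, let $V$ be a subquotient of a Gauss–Manin connection of*
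$$\Bigl(\mathcal O_X,\ d+df+\sum\alpha_i\,dg_i/g_i\Bigr).$$

1. *On every $p$-adic annulus, the exponents of every Robba subquotient of $V$ lie in $\mathbb Q+\sum\mathbb Q\alpha_i$.*
2. *If $S=\mathbb A^1$ and $L\in k[x,\frac d{dx}]$ defines $V$, then $L$ has finite dimensional cokernel on $\mathcal O(D)$ for every open disc $D$ over $\mathbb C_p$.*

The $\alpha_i$ need not belong to $\mathbb Z_p$, the function $f$ may have any size and any degeneracy, and the family may have arbitrary reduction.

Theorem 1 follows from a stability theorem. Let $\Sigma\subset\mathbb C_p$ be a countable $\mathbb Q$-vector space containing $1$ and no Liouville number, for instance $\Sigma=k$. Call a connection on a $k$-curve *$\Sigma$-quasi-unipotent* if, around all but countably many Berkovich points of type 3, a finite cover turns it into a successive extension of modules $t^\sigma$ with $\sigma\in\Sigma$. In higher dimension, require this along every curve.

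**Theorem 2** (Thm. 5.1). *The $\Sigma$-quasi-unipotent holonomic complexes on smooth quasi-projective $k$-varieties are stable under direct image, inverse image, tensor product, duality, and passage to subquotients of cohomology modules.*

The essential case is a family of curves over a curve. We base change to the field $F$ of a point of type 3 of the base, and compute the Gauss–Manin connection from the local cohomology of a Berkovich curve over $F$. The difficult contributions come from points of type 2. There we show that the solvable part of the connection is built from external products of a connection on the fibre and a connection on the base. Working with type 3 has two advantages. The residue field of $F$ is that of $\mathbb C_p$, so that neighbourhoods of these points do not depend on the base. Moreover, outside a countable set of points, solutions over $F$ are automatically overconvergent.

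The closest earlier results concern two special situations. For connections without twist, one has Grosse-Klönne's finiteness theorem [GK] and the recent monodromy theorems of $p$-adic Hodge theory [DMY], [Du]. For irrational exponents in $\mathbb Z_p$, one has the work of Shiho [Sh], Caro [Ca] and Miyatani [Mi] on isocrystals and arithmetic $\mathcal D$-modules, hence on solvable equations.

Several of our tools are borrowed. The use of finite covers for non-solvable equations appears in [Ke2]. Section 3.1 adapts arguments of Robba and Dwork–Robba [Ro], [DR] to two variables. Section 3.2 combines transport by Taylor solutions, as in [Pu], with the operators used by Kedlaya [Ke3] and Shiho [Sh] to propagate unipotence. The passage from direct images to duality follows Deligne [De].

We do not prove the conjecture for all equations with algebraic coefficients. A Heun equation with an arbitrary algebraic accessory parameter, for example, is not covered.

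## 1. Notations

We set $K=\mathbb C_p$. The subfield $k$ is countable and dense.

### 1.1. Liouville numbers

A number $a\in\mathbb Z_p-\mathbb Z$ is *Liouville* if $\liminf_{|n|\to\infty}|a-n|^{1/|n|}<1$. Algebraic numbers are not Liouville. We fix $\Sigma$ as in the introduction.

If $a\in\mathbb Z_p$ is neither Liouville nor a non-zero integer, then
$$\Bigl|\prod_{0<|j|\le m}(a-j)\Bigr|\ \ge\ |m!|^2e^{-o(m)}.\tag{1.1}$$
Indeed, among $m$ consecutive factors, the product of all but the smallest has absolute value at least $|(m-1)!|$.

### 1.2. Differential equations

A differential module is *solvable* at a point of a Berkovich curve if it is trivial on the generic disc of that point. A module on an open annulus is a *Robba module* if it is solvable along the whole skeleton. We denote by $e^f$ and $g^\sigma$ the rank one connections $d+df$ and $d+\sigma\,dg/g$.

A module on an open annulus with coordinate $t$, or on a germ of annulus, is *$\Sigma$-unipotent* if it is a successive extension of modules $t^\sigma$ with $\sigma\in\Sigma\cap\mathbb Z_p$. This does not depend on $t$, since $(1+h)^\sigma$ converges for $|h|<1$.

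Because $\Sigma$ has no Liouville number, $t^\sigma$ has no de Rham cohomology unless $\sigma\in\mathbb Z$. So a $\Sigma$-unipotent module $N$ has a basis in which $t\frac d{dt}$ acts by a constant matrix, no two of whose eigenvalues differ by a non-zero integer. In particular its cohomology does not change on passing to a subannulus, and the residue pairing between $H^1(N)$ and $H^0(N^\vee)$ is perfect.

We use four known results. The first three hold over any complete extension of $K$.

**(A) Variation of the radii** [NP-I], [NP-II], [Ke2]. The radii of convergence are continuous and piecewise log-affine along segments. They have no break at points of type 3, and are constant around points of type 4.

**(B) Decomposition** [DR], [Ke1, Ch. 10, 12], [NP-III]. At a point $x$ of type 2 or 3, a module over $\mathscr H(x)$ or $\mathcal O_x$ is the direct sum of a solvable module and a module without solvable constituent. On an open annulus along which the radii are log-affine, this decomposition is global, and the first summand is the Robba part. On an open disc where the radii are constant, a module is the direct sum of a trivial module and a module all of whose radii are smaller than that of the disc.

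**(C) The $p$-adic Fuchs theorem** [CM2], [Ke1, Ch. 13]. A Robba module on an open annulus which is $\Sigma$-unipotent on a subannulus is $\Sigma$-unipotent.

**(D) The index theorem** [CM3], [NP-IV, Thm. 3.4.5], [NP-V, §3]. Let $Y\ne\mathbb P^{1,\mathrm{an}}_K$ be the complement in $\mathbb P^{1,\mathrm{an}}_K$ of finitely many disjoint closed discs, and let $V$ be a differential equation on $Y$. Assume that at each end of $Y$ there is an annulus on which $V$ and $\operatorname{End}V$ have log-affine radii and $\Sigma$-unipotent Robba parts. Then the de Rham cohomology of $V$ is finite dimensional. If $Y$ is a disc, the same holds for the meromorphic cohomology of a free module with finitely many poles.

## 2. Quasi-unipotence at points of type 3

### 2.1. Definitions

Let $S$ be a smooth connected $k$-curve with function field $E$. A *place* of $E$ will mean a point $y$ of type 3 of $S_K^{\mathrm{an}}$. Set $F=\mathscr H(y)$ and $F^\dagger=\mathcal O_y$.

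Since $E$ is dense in $F$, some $t\in E$ identifies a neighbourhood of $y$ with an annulus, and $y$ with the point of its skeleton of some radius $r\notin|K^\times|$. Then $F$ consists of the Laurent series converging on $|t|=r$, and $F^\dagger$ of those converging on an open annulus containing that circle.

The field $F^\dagger$ is Henselian with algebraically closed residue field, so its finite Galois extensions are solvable. The finite extensions of $F$ and of $F^\dagger$ come from places of finite extensions of $E$.

**Definition 2.1.1.** A differential module over $F$ or $F^\dagger$ is *$\Sigma$-quasi-unipotent* if, over a finite extension, it becomes a successive extension of modules $t^\sigma$ with $\sigma\in\Sigma$. A differential module $V$ over $E$ is *$\Sigma$-quasi-unipotent* if $V\otimes F^\dagger$ is so at all but countably many places.

For $f\in F^\dagger$, the series $\exp(p^nf)$ converges for large $n$, and its $p^n$-th root trivializes $e^f$. This applies in particular to $(1+h)^\sigma=e^{\sigma\log(1+h)}$ with $|h|<1$. Every non-zero $g\in F^\dagger$ has the form $ct^n(1+h)$. Therefore:
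$$e^f\ \text{ and }\ g^\sigma\ (\sigma\in\Sigma)\ \text{ are $\Sigma$-quasi-unipotent.}\tag{2.1}$$

It follows that Definition 2.1.1 is independent of $t$, and can be checked after a finite extension. The property is stable under subquotients, extensions, tensor products and duals. It is also stable under restriction of scalars along a finite extension, as one sees over a Galois closure.

### 2.2. Exponents

**Lemma 2.2.1.** *A $\Sigma$-quasi-unipotent module $V$ over $F^\dagger$ which is solvable at $y$ is $\Sigma$-unipotent.*

*Proof.* Assume first that $V$ has rank one. By (A) it is a Robba module near $y$, so $V\cong t^\nu$ with $\nu\in\mathbb Z_p$ [Ke1, Ch. 13]. Over a finite extension $t^\nu\cong t^\sigma$ with $\sigma\in\Sigma$. Comparing residues gives $\nu-\sigma\in\mathbb Q$, so $\nu\in\Sigma$.

In general, the rank one case shows that $V$ is $\Sigma$-unipotent over a finite Galois extension. Its group is solvable, so it suffices to descend along a cyclic extension $R$ of $F^\dagger$. We may assume that $V$ is irreducible.

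Let $t'$ be a coordinate of $R$, and let $t'^\nu\subset V\otimes R$, with $\nu\in\mathbb Z_p$. The conjugates of $t'$ have the form $ct'(1+h)$, so $t'^\nu$ is isomorphic to its conjugates. The sum of its copies in $V\otimes R$ therefore descends to $V$. Hence $V\otimes R\cong(t'^\nu)^n$.

A generator of the Galois group acts on the algebra $M_n(K)$ of horizontal endomorphisms by an inner automorphism. The fixed algebra has dimension at least $n$, and it equals $K$ by Schur's lemma. So $n=1$, and the first case applies. $\square$

**Corollary 2.2.2.** *Let $V$ be a $\Sigma$-quasi-unipotent connection on $S$. On any open annulus in $S_K^{\mathrm{an}}$, every Robba subquotient of $V$ is $\Sigma$-unipotent.*

*Proof.* The skeleton contains uncountably many places. Apply Lemma 2.2.1 at a non-exceptional one, and then (C). $\square$

### 2.3. Automatic overconvergence

**Proposition 2.3.1.** *Let $V$ be a differential module over $E$. At all but countably many places, if $V\otimes F$ is $\Sigma$-quasi-unipotent, then so is $V\otimes F^\dagger$.*

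*Proof.* Let $0\ne L\in K[t,\frac d{dt}]$. The formal solutions $\sum_{n\in\mathbb Z}f_nt^n$ of $L$ form a finite dimensional space, because the $f_n$ satisfy a recurrence whose extreme coefficients are non-zero polynomials in $n$. Their inner and outer radii of convergence therefore take finitely many values. If $r$ is not one of these values, every solution converging on $|t|=r$ converges on an open annulus around that circle.

Now let $S'\to S$ be a finite cover with function field $E'$, and let $V'$ be a differential module over $K(S')$. For each non-constant $t'\in E'$, the coordinates of the horizontal sections of $V'$ satisfy fixed equations with coefficients in $K[t']$. There are countably many $t'$. Hence, at all but countably many places of $E'$, every horizontal section of $V'$ over $F'$ is defined over $F'^\dagger$.

Apply this to the countable family of modules
$$V'=\textstyle\bigwedge^jV\otimes t^{-\sigma},$$
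indexed by $E'$, $j$, $t\in E^\times$ and $\sigma\in\Sigma$, and discard the images in $S_K^{\mathrm{an}}$ of the exceptional places.

At a remaining place, suppose that $V\otimes F'$ has a flag with graded pieces $t^{\sigma_1},t^{\sigma_2},\dots$. Its $j$-th step gives a decomposable horizontal section of $\bigwedge^jV\otimes t^{-\sigma_1-\dots-\sigma_j}$. These sections are defined over $F'^\dagger$. So the flag descends to $F'^\dagger$, with the same graded pieces. $\square$

## 3. Connections in two variables around a Gauss point

We keep the place $y$ and introduce a second variable $u$. For $\lambda>1$, and finitely many $a_i\in K^\circ$ with distinct reductions, set
$$U_\lambda=\{|u|\le\lambda,\ |u-a_i|\ge\lambda^{-1}\},\qquad A_\lambda=\{r/\lambda\le|t|\le r\lambda\}.$$
We call $U_\lambda\times A_\lambda$ a *box*. Taking limits over $\lambda$ and the $a_i$, put
$$\mathcal G_0=\varinjlim\mathcal O(U_\lambda),\qquad\mathcal G=\varinjlim\mathcal O(U_\lambda\times A_\lambda).$$

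The ring $\mathcal G_0$ is the local ring of the Gauss point, and is a field. So is $\mathcal G$: since $r\notin|K^\times|$, a non-zero series $\sum f_n(u)t^n$ has a single dominant term for the Gauss norm of radii $(1,r)$, and this term remains dominant on a small box. Let $\widehat{\mathcal G}_0$ and $\widehat{\mathcal G}$ be the completions. Then $\widehat{\mathcal G}$ is the field of a point of the $u$-line over $F$, and also of a point of the $t$-line over $\widehat{\mathcal G}_0$.

By a *$\mathcal G$-module* we mean a finite dimensional vector space with commuting connections $\nabla_u,\nabla_t$. It may be solvable in $u$ or in $t$. A $\mathcal G$-module, together with any finite number of subquotients, comes from free modules on a box. We can thus restrict it to $t=t_0$ for $|t_0|$ close to $r$. We can also restrict it to $u=u_0$ for *general* $u_0\in K^\circ$, meaning outside finitely many residue classes. This gives a module $N_{u_0}$ over $F^\dagger$.

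### 3.1. Decomposition

Let $(\partial,\rho)$ be $(\partial_u,1)$ or $(\partial_t,r)$. The ring $\mathcal D=\widehat{\mathcal G}\langle\partial\rangle$ carries the operator norm
$$\bigl\|\textstyle\sum c_j\partial^j\bigr\|=\max|c_j|\,|j!|\,\rho^{-j}.$$
If $Q$ has coefficients in $\mathcal G$, its norm on the functions of a box is at most $\|Q\|+o(1)$ as the box shrinks. The same holds on $\mathcal O(U_\lambda)\widehat\otimes F$.

**Lemma 3.1.1.** *Suppose that $\mathcal L=\partial+G$ defines a module over $\widehat{\mathcal G}$ without solvable constituent. Then there are matrices $Q,Q'$ over $\mathcal G\langle\partial\rangle$ with $\|Q\mathcal L-1\|<1$ and $\|\mathcal LQ'-1\|<1$.*

*Proof.* The dual module is $\mathcal D^n/\mathcal D^n\mathcal L$. Give it the quotient seminorm. On its separated quotient we have $\|\partial^j\|\le|j!|\rho^{-j}$, so that quotient is solvable, hence zero. Thus $\mathcal D^n\mathcal L$ is dense, which gives $Q$. The same argument for the formal adjoint gives $Q'$. By density their coefficients can be taken in $\mathcal G$. $\square$

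**Lemma 3.1.2.** *Let $N$ be a $\mathcal G$-module. For either derivation, the decomposition (B) of $N\otimes\widehat{\mathcal G}$ descends to a decomposition of $\mathcal G$-modules.*

*Proof.* Write $N\otimes\widehat{\mathcal G}=N_1\oplus N_2$. Choose a basis of $N$ close to a basis adapted to this decomposition. The matrix of the connection is then $(G_{ij})_{i,j=1,2}$, with $G_{12},G_{21}$ as small as we wish. The graph of a matrix $Z$ is stable if and only if
$$\mathcal L(Z):=\partial Z+G_{22}Z-ZG_{11}=ZG_{12}Z-G_{21}.\tag{3.1}$$

The module $\operatorname{Hom}(N_1,N_2)$ has no solvable constituent. Take $Q,Q'$ for it from Lemma 3.1.1. If the basis is close enough, the same $Q,Q'$ work for $\mathcal L$. So $\mathcal L$ is invertible over $\widehat{\mathcal G}$ and on small boxes, with a bound on its inverse that does not depend on the basis.

By the contraction principle, (3.1) has a small solution on a box, and it is the only small solution over $\widehat{\mathcal G}$. Its graph is therefore $N_1$. The same applies to $N_2$.

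Finally, the other derivation induces linear $\partial$-horizontal maps $N_1\to N_2$ and $N_2\to N_1$. These vanish, so it preserves both summands. $\square$

### 3.2. Extension of eigenvectors

We call $N$ *strongly solvable* if it is solvable in $u$ for the Gauss norms of radii $(1,\rho)$, for all $\rho$ close to $r$. This passes to subquotients, to duals, to twists by modules over $F^\dagger$, and to finite extensions of $F$.

For such an $N$ and a general $u_0$, let $D$ be the open unit disc centred at $u_0$. By the maximum principle, the Taylor solution of $\nabla_u$ at $u_0$ and its inverse converge on $D\times A_\lambda$, for $\lambda$ close to $1$. By integrability they give an isomorphism compatible with both connections:
$$N|_{D\times A_\lambda}\ \cong\ \mathcal O(D)\,\widehat\otimes\,N_{u_0}|_{A_\lambda}.\tag{3.2}$$

**Proposition 3.2.1.** *Let $N\ne0$ be strongly solvable, and suppose that $N_{u_0}$ is $\Sigma$-unipotent for some general $u_0$. Then $t\nabla_t$ has an eigenvector in $N$ with eigenvalue in $\Sigma$.*

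*Proof.* We may take $u_0=0$. Put $\vartheta=t\nabla_t$. Choose a basis of $N_{u_0}$, defined on $A_\lambda$, in which $\vartheta$ has a constant matrix $B$ as in Section 1.2. Let $P$ be the minimal polynomial of $B$ and $\sigma$ one of its roots. Set
$$T_m(X)=\frac{P(X)}{X-\sigma}\prod_{0<|j|\le m}\frac{P(X-j)}{P(\sigma-j)}.$$
The matrix $T=T_0(B)$ is non-zero and satisfies $BT=\sigma T$. Moreover
$$T_m(B)=T,\qquad T_m(B+n)=0\ \ (0<|n|\le m),\qquad\sup_{n\in\mathbb Z}\|T_m(B+n)\|\le e^{o(m)}.\tag{3.3}$$

Only the last estimate needs proof. The polynomial $\prod_{0<|j|\le m}(X-j)/m!^2$ is integer valued, so each of its derivatives of fixed order is bounded on $\mathbb Z_p$ by a power of $2m$. The eigenvalues of $B+n$ and the roots of $P$ lie in $\mathbb Z_p$, and the Jordan blocks have bounded size. This bounds the numerator, and (1.1) bounds the denominator.

Let $v$ be a section of $N$ on $U_\lambda\times A_\lambda$ whose value at $u=0$ is a basis vector not killed by $T$. Put $d_m=(T_{m+1}-T_m)(\vartheta)v$. Since $\vartheta$ is bounded on the box, (1.1) gives a constant $c>1$ with
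$$\|d_m\|_{U_\lambda\times A_\lambda}=O(c^m).\tag{3.4}$$

Let $D_\mu$ be the closed disc of radius $\mu<1$. Using (3.2), write $v=\sum v_n(u)t^n$ on $D_\mu\times A_\lambda$. The operator $\vartheta$ acts on the $n$-th term by $B+n$. So (3.3) gives
$$\|d_m\|_{D_\mu\times A_{\sqrt\lambda}}\le c_\mu\,e^{o(m)}\lambda^{-m/2}.\tag{3.5}$$
The rate of decay here does not depend on $\mu$.

We interpolate between (3.4) and (3.5). For $0\neq f\in\mathcal O(U_\lambda)$, let $\ell_\mu,\ell_1,\ell_\lambda$ be the logarithms of its norms on $D_\mu$, at the Gauss point, and on $U_\lambda$. Let $s$ be the number of holes of $U_\lambda$, including the one at infinity.

The slopes of $\log|f|$ out of the Gauss point sum to zero. In a direction without a hole the slope is at most $0$. In a direction with a hole it is at most $(\ell_\lambda-\ell_1)/\log\lambda$, by convexity. This bounds the slope towards $0$ from below, and convexity in that direction gives
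$$\ell_1-\ell_\mu\le\eta(\ell_\lambda-\ell_1),\qquad\eta=\frac{s\log(1/\mu)}{\log\lambda}.$$
For $\eta<1$, convexity also gives $\log\|f\|_{U_{\lambda^\eta}}\le(1-\eta)\ell_1+\eta\ell_\lambda$. Hence
$$\|f\|_{U_{\lambda^\eta}}\le\|f\|_{D_\mu}^{1-\varepsilon}\,\|f\|_{U_\lambda}^{\varepsilon},\qquad\varepsilon=\frac{2\eta}{1+\eta}.$$

Choose $\mu$ so close to $1$ that $\lambda^{-(1-\varepsilon)/2}c^\varepsilon<1$. Apply the last inequality to each Laurent coefficient in $t$ of the coordinates of $d_m$, in a basis of $N$ on the box. We find that $T_m(\vartheta)v$ converges on a smaller box, to a section $w$.

Over $D_\mu$ we have $w=Tv_0(u)$, which is non-zero and satisfies $\vartheta w=\sigma w$. By analytic continuation this equation holds on the whole smaller box. $\square$

## 4. Families of curves

Let $C\subset\mathbb A^1\times S$ be the complement of a divisor, and let $x$ be the coordinate on $\mathbb A^1$. Let $\mathcal M$ be a vector bundle on $C$ with an integrable connection. The de Rham cohomology groups $H^0,H^1$ of its generic fibre are finite dimensional differential modules over $E$.

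**Theorem 4.0.1.** *If the pull-back of $\mathcal M$ to every curve is $\Sigma$-quasi-unipotent, then so are $H^0$ and $H^1$.*

The module $H^0$ embeds in the pull-back of $\mathcal M$ by a rational section, so only $H^1$ needs a proof. After replacing $S$ by an open subset of a finite cover, we may assume that $\mathcal M$ is free and that the divisor is a union of sections.

### 4.1. Choice of the place

Given $a\in E$ and $b\in E^\times$, the substitution $x=a+bu$ turns $\mathcal M$ into a $\mathcal G$-module. Let $\mathcal M^{\mathrm{sol}}$ be its $u$-solvable summand (Lemma 3.1.2).

**Lemma 4.1.1.** *For fixed $a,b$, the module $\mathcal M^{\mathrm{sol}}$ is strongly solvable at all but countably many places.*

*Proof.* The projector onto $\mathcal M^{\mathrm{sol}}$ is defined over $\widehat{\mathcal G}_0\widehat\otimes\mathcal O(A)$ for some closed annulus $A$ around $y$. We can take $A$ in a countable family, by choosing its coordinate in $E$ and its radii in $|K^\times|$.

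The horizontal endomorphisms of $\mathcal M$ over this ring form a finite dimensional $K$-algebra. They preserve the decomposition (B), so the projector is a central idempotent. Thus only countably many pairs of an annulus and a projector occur.

For each pair, the $u$-radius of the image at $(1,\rho)$ is a log-concave function of $\log\rho$, bounded by $1$. The set where it equals $1$ is therefore an interval. It suffices to discard the end points of these intervals. $\square$

There are countably many finite extensions $E'/E$. So all but countably many places $y$ have the following properties at every place above $y$ of every $E'$:

* for each $c\in C(E')$ above the generic point of $S$, the module $c^*\mathcal M\otimes F'^\dagger$ is $\Sigma$-quasi-unipotent;
* the conclusion of Lemma 4.1.1 holds for all $a\in E'$ and $b\in E'^\times$.

We fix such a place. These properties are preserved when we extend $E$ and $F$. By Proposition 2.3.1 it is enough to prove that $H^1\otimes F$ is $\Sigma$-quasi-unipotent.

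### 4.2. Separation of the variables

**Proposition 4.2.1.** *After a finite extension of $F$, the module $\mathcal M^{\mathrm{sol}}$ is a successive extension of modules $N_0\otimes\chi$, where $\chi$ is a $\Sigma$-quasi-unipotent module of rank one over $F^\dagger$, and $N_0$ is a differential module over $\mathcal G_0$. Each $N_0$ is a subquotient of the restriction to $\mathcal G_0$ of a $\Sigma$-quasi-unipotent module over $k(u)$.*

*Proof.* By induction on the rank, it suffices to find such a submodule in any non-zero quotient $N$ of $\mathcal M^{\mathrm{sol}}$.

Choose a general $u_0\in k$. The module $N_{u_0}$ is a subquotient of $c^*\mathcal M\otimes F^\dagger$, with $c=a+bu_0$. After a finite extension it therefore contains a $\Sigma$-quasi-unipotent module $\chi$ of rank one. By (3.2), the module $N'=N\otimes\chi^{-1}$ has a non-zero section $w$ on $D\times A_\lambda$ with $\nabla_tw=0$.

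We claim that the $t$-solvable summand $N''$ of $N'$ is non-zero. Otherwise Lemma 3.1.1 gives $Q$ with $\|Q\nabla_t-1\|<1$. This inequality persists on the set $|u-u_0|=\mu$, $|t|=r$, for $\mu<1$ close to $1$. Hence $w$ vanishes there, and so everywhere, a contradiction.

Now choose $u_1\in k$ general for $N''$. By the maximum principle $N''_{u_1}$ is solvable at $y$. It is also $\Sigma$-quasi-unipotent, hence $\Sigma$-unipotent by Lemma 2.2.1. Proposition 3.2.1 gives an eigenvector of $t\nabla_t$ in $N''$. After multiplying $\chi$ by some $t^\sigma$, we obtain
$$N_0:=\ker\bigl(\nabla_t,\ N\otimes\chi^{-1}\bigr)\ne0.$$

This is a $\nabla_u$-stable vector space over the field of constants $\mathcal G_0$ of $\partial_t$. By the Wronskian lemma, $N_0\otimes_{\mathcal G_0}\mathcal G\to N\otimes\chi^{-1}$ is injective.

Finally restrict to $t=t_0$, with $t_0\in k$ and $|t_0|$ close to $r$. This exhibits $N_0$ as a subquotient of the restriction of $\mathcal M$ to a fibre of $C$ over a point of $S(k)$. That restriction is $\Sigma$-quasi-unipotent by hypothesis. $\square$

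### 4.3. Local cohomology

Let $X\subset\mathbb A_F^{1,\mathrm{an}}$ be the analytification of $C_F$. A bounded derivation extends uniquely to rational localizations, so $\partial_t$ extends to $\mathcal O_X$ with $\partial_tx=0$. Hence $\nabla_t$ acts on the cohomology sheaves $\mathcal H^0,\mathcal H^1$ of the de Rham complex of $\mathcal M$ relative to $F$. By Cartan's formula, this action is unchanged if we hold $u=(x-a)/b$ constant instead of $x$.

**Lemma 4.3.1.** *For every connected open $W\subset X$, the module $\mathcal H^0(W)$ is $\Sigma$-quasi-unipotent. The same holds with $\mathcal M^\vee$ in place of $\mathcal M$.*

*Proof.* A non-empty $W$ contains a point $c$ algebraic over $E$. On horizontal sections, evaluation at $c$ is injective and commutes with $\nabla_t$. So $\mathcal H^0(W)$ embeds in $c^*\mathcal M\otimes F(c)$. $\square$

**Proposition 4.3.2.** *Let $\xi\in X$. Every finite dimensional $\nabla_t$-stable $F$-subspace of the stalk $\mathcal H^1_\xi$ is $\Sigma$-quasi-unipotent.*

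*Proof.* We may replace $F$ by a finite extension and $\xi$ by any point above it, since the trace shows that the map on stalks is injective.

*Types 1 and 4.* Here the stalk is zero. For type 1 this is Cauchy's theorem. For type 4, a class defines an extension $\mathcal E$ of $\mathcal O$ by $\mathcal M$ on a disc around $\xi$. By (A) we may assume that the radii of $\mathcal E$ are constant. In the decomposition (B), the summand with small radii has no solvable constituent near the boundary of the disc, so it maps to zero in $\mathcal O$. The trivial summand therefore surjects onto $\mathcal O$, and the extension splits.

*Type 2.* We may assume that $\xi$ is the Gauss point of a coordinate $u=(x-a)/b$ with $a,b\in E$. Since $F$ and $K$ have the same residue field,
$$\mathcal O_\xi=\varinjlim\mathcal O(U_\lambda)\widehat\otimes F.$$
By Lemma 3.1.1 the complement of $\mathcal M^{\mathrm{sol}}$ contributes nothing to the stalk.

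Consider a graded piece $N_0\otimes\chi$ of Proposition 4.2.1. Let $U$ be the open set obtained by making the inequalities strict in a sufficiently small $U_\lambda$. By (A) and Corollary 2.2.2, the module $N_0$ satisfies the hypotheses of (D) on $U$. So there are sections $\omega_1,\dots,\omega_h$ such that
$$N_0(U)\oplus K^h\to N_0(U),\qquad(v,(c_i))\mapsto\nabla_uv+\textstyle\sum c_i\omega_i$$
is surjective.

A continuous surjection of Fréchet spaces lifts null sequences. Expanding in powers of $t$, we see that the map remains surjective after applying $\widehat\otimes F$. Thus $H^1(U_F,N_0\otimes\chi)$ is a quotient of $\chi^h$.

In the limit, the stalk for $N_0\otimes\chi$ is a sum of copies of $\chi$. By right exactness of $\mathcal H^1$, the stalk for $\mathcal M$ has a finite filtration whose graded pieces are such sums. The claim follows.

*Type 3.* We may assume that $\xi$ lies on the skeleton of an open annulus $W$ centred at $a\in E$, along which the radii are log-affine. Let $N$ be the Robba part of $\mathcal M$ on $W$. It is stable under $\nabla_t$, as in Lemma 3.1.2. Its complement has no $H^1$ over $\mathcal O_\xi$, because by (B) every extension of $\mathcal O$ by that complement splits.

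After a finite extension, the skeleton of $W$ contains the Gauss point of a coordinate $u=(x-a)/b$. By Proposition 4.2.1, on a subannulus $1<|u|<\lambda$ the module $N$ is a successive extension of modules $N_0\widehat\otimes F$. These $N_0$ are Robba modules there, so they are $\Sigma$-unipotent by Corollary 2.2.2. By (C), $N$ is $\Sigma$-unipotent on $W$.

Hence $\mathcal H^1_\xi=H^1(W,N)$ is dual to $H^0(W,N^\vee)$. The residue pairing is compatible with $\nabla_t$, so Lemma 4.3.1 concludes the proof. $\square$

### 4.4. From local to global cohomology

The next lemma is the easy half of Baldassarri's comparison theorem [Ba].

**Lemma 4.4.1.** *The map $H^1\otimes F\to\mathcal M(X)/\nabla_x\mathcal M(X)$ is injective.*

*Proof.* Let $v\in\mathcal M(X)$ be such that $\nabla_xv$ is algebraic. Each coordinate $f$ of $v$ satisfies $Lf\in F(x)$ for some non-zero $L\in E[x,\partial_x]$. We show that $f$ is meromorphic at each puncture, infinity included.

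In a local coordinate $z$, and up to a power of $z$, write $L=\sum_{j=0}^dz^jP_j(z\partial_z)$ with $P_0\ne0$ and $d\ge1$. The Laurent coefficients of $f$ satisfy
$$P_0(n)f_n=-\sum_{j=1}^dP_j(n-j)f_{n-j}\qquad(n\ll0).$$
Let $c$ bound all the $|P_j|$ on $\mathbb Z$, and set $\mu_n=\max_{0\le j<d}|f_{n-j}|$. Then $\mu_n\le c\,|P_0(n)|^{-1}\mu_{n-1}$.

The fields $E$ and $K$ are linearly disjoint over $k$ in $F$, so the roots of $P_0$ in $\mathbb Z_p$ are algebraic numbers. The other roots are at positive distance from $\mathbb Z_p$. The argument for (1.1) therefore gives $\mu_n\le c_1^{m}\mu_{n-m}$ for fixed $n\ll0$ and large $m$.

Since $f$ converges on a punctured disc, $\mu_{n-m}$ decreases faster than any geometric sequence. Hence $\mu_n=0$. $\square$

*Proof of Theorem 4.0.1.* Let $H'\subset H^1\otimes F$ be the submodule of classes that vanish in every stalk. The quotient by $H'$ embeds in a finite product of stalks, so it is $\Sigma$-quasi-unipotent by Proposition 4.3.2.

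Exhaust $X$ by connected, relatively compact open sets $Y_n$. A form exact on every $Y_n$ is exact on $X$, because its primitives form a decreasing sequence of non-empty finite dimensional affine spaces. By Lemma 4.4.1 and finite dimensionality, there is thus some $Y=Y_n$ on which no non-zero class of $H'$ is exact.

Cover the closure of $Y$ by finitely many connected open sets $W_i$ on which all classes of $H'$ are exact. Taking differences of local primitives embeds $H'$, compatibly with $\nabla_t$, in the Čech group $\check H^1(\{W_i\cap Y\},\mathcal H^0)$. This is a subquotient of
$$\bigoplus_{i,j}\mathcal H^0(W_i\cap W_j\cap Y).$$
These intersections are connected, since $X$ is a tree. By Lemma 4.3.1, $H'$ is $\Sigma$-quasi-unipotent.

So $H^1\otimes F$ is $\Sigma$-quasi-unipotent at all but countably many places, and Proposition 2.3.1 concludes the proof. $\square$

## 5. The six operations

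Varieties are now smooth and quasi-projective over $k$. We use the standard formalism of holonomic $\mathcal D$-modules [HTT]. Let $\mathcal Q(X)$ consist of the bounded holonomic complexes $M$ such that, for every morphism $c$ from a smooth connected curve to $X$, the cohomology modules of $c^!M$ at the generic point are $\Sigma$-quasi-unipotent.

**Theorem 5.1.** *The categories $\mathcal Q(X)$ are stable under $f_+$, $f^!$, $\otimes$ and the duality $\mathbb D$, and under passage to subquotients of cohomology modules.*

*Proof.* By definition $\mathcal Q$ is stable under cones, direct summands, $f^!$ and $\otimes$. Membership can be tested on the strata of a stratification. By base change $\mathcal Q$ is also stable under $j_+$ for an immersion $j$. If the cohomology modules of $M\in\mathcal Q(X)$ are connections, then they and their subquotients lie in $\mathcal Q(X)$, because pull-back is exact on connections.

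*Direct images.* Factor $f:X\to Y$ through an immersion into $\mathbb P^n\times Y$, and stratify $\mathbb P^n$ by affine spaces. This reduces us to the projection $\mathbb A^1\times Y\to Y$. By base change we may assume that $Y$ is a curve, and shrink it.

Then the cohomology modules of $M$ are connections outside a divisor $Z$ which is finite étale over $Y$. Let $i$ be the inclusion of $Z$ and $j$ that of its complement, and consider the triangle
$$i_+i^!M\to M\to j_+j^!M.\tag{5.1}$$
The direct image of the first term lies in $\mathcal Q(Y)$ by restriction of scalars. That of the third lies in $\mathcal Q(Y)$ by Theorem 4.0.1.

*Duality.* We prove by induction on $n$ that, for $M\in\mathcal Q(\mathbb A^n\times Y)$, the complex $\mathbb DM$ lies in $\mathcal Q$ over a dense open subset of $Y$. This suffices: the question is local, so we may embed $X$ in an affine space and take $Y$ to be a point.

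For $n=0$, shrink $Y$ until the cohomology modules are connections. For $n>0$, let $\overline M$ be the direct image of $M$ on $\mathbb P^n\times Y$, and let $\pi$ be the projection to $Y$. On each standard chart, apply the induction hypothesis to each coordinate projection to $\mathbb A^1\times Y$. After shrinking $Y$, we find that $\mathbb D\overline M$ lies in $\mathcal Q$ outside a closed subvariety $i:Z\to\mathbb P^n\times Y$ which is finite étale over $Y$.

After shrinking $Y$ again, $\pi_+\mathbb D\overline M=\mathbb D\pi_+\overline M$ lies in $\mathcal Q$ by the case $n=0$. The triangle (5.1) and the stability under direct images then show that $(\pi i)_+i^!\mathbb D\overline M$ lies in $\mathcal Q$. Its pull-back to $Z$ contains $i^!\mathbb D\overline M$ as a direct summand. Hence $\mathbb D\overline M\in\mathcal Q$.

*Subquotients.* First, the minimal extension of a connection in $\mathcal Q$ lies in $\mathcal Q$. Indeed it is built, one smooth stratum at a time, from direct images and from cones with truncations of complexes $\mathbb Di^!\mathbb D(\cdot)$ whose cohomology modules are connections [BBD, 1.4.23].

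Now let $M\in\mathcal Q(X)$. We treat the simple constituents of its cohomology by descending induction on the dimension of their support. Let $i:Z\to X$ be such a support. After shrinking $X$ around the generic point of $Z$, we may assume that $Z$ is smooth, that every constituent with a different support lies in $\mathcal Q$, and that the modules on $Z$ considered below are connections.

Work modulo the Serre subcategory of connections lying in $\mathcal Q(Z)$. Then $H^a(i^!H^bM)=0$ for $a\ne0$, and $H^0(i^!H^bM)$ is a successive extension of the constituents of $H^bM$ supported on $Z$. The spectral sequence therefore identifies $H^0(i^!H^bM)$ with $H^b(i^!M)$, which is zero in the quotient category. So these constituents are minimal extensions of connections in $\mathcal Q(Z)$. $\square$

## 6. Application to Dwork's conjecture

Let now $\Sigma\subset k$ be any $\mathbb Q$-vector space containing $1$. Consider the smallest class of holonomic modules which contains $e^x$ on $\mathbb A^1$ and the $x^\alpha$ on $\mathbb G_m$ for $\alpha\in\Sigma$, and is stable under subquotients, extensions, and the cohomology modules of $f_+$, $f^!$, $\otimes$ and $\mathbb D$. We call its members *$\Sigma$-geometric*.

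**Theorem 6.1.** *Let $V$ be a $\Sigma$-geometric connection on a curve. For every prime $p$ and every embedding $k\subset\mathbb C_p$:*

1. *Every Robba subquotient of $V$ on an open annulus is a successive extension of modules $t^\sigma$, with $\sigma\in\Sigma\cap\mathbb Z_p$.*
2. *If $V$ is defined over $k(x)$ by an operator $L\in k[x,\frac d{dx}]$, then $L$ has finite dimensional kernel and cokernel on $\mathcal O(D)$ for every open disc $D$ over $\mathbb C_p$.*

*Proof.* By (2.1) the generators lie in $\mathcal Q$. By Theorem 5.1 so do $V$, $V^\vee$ and $\operatorname{End}V$. Corollary 2.2.2 gives the first assertion.

Let $Z$ be the set of zeros in $D$ of the leading coefficient of $L$, and let $\mathcal O(D)[*Z]$ be the ring of functions with poles in $Z$. By (A) and the first assertion, the companion module of $L$ satisfies the hypotheses of (D) at the boundary of $D$. So $L$ has finite dimensional kernel and cokernel on $\mathcal O(D)[*Z]$.

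The same holds on the space $\mathcal O(D)[*Z]/\mathcal O(D)$ of principal parts. Indeed, at a point of $Z$ with local coordinate $z$, the leading term of $Lz^{-n}$ is $P(n)z^{d-n}$ for large $n$, with a fixed integer $d$ and a non-zero polynomial $P$. The snake lemma gives the second assertion. $\square$

Theorem 1 is the case $\Sigma=\mathbb Q+\sum\mathbb Q\alpha_i$, since $e^f\prod g_i^{\alpha_i}$ is a tensor product of pull-backs of the generators.

**Remark 6.2.** The class of $k$-geometric modules is stable under Fourier transform and under additive and multiplicative convolution. It contains all Picard–Fuchs equations, the equations of all Euler–Laplace integrals with algebraic parameters, and, by the algorithms of Katz and Arinkin [Ka], [Ar], all irreducible rigid connections over $k$. By Theorem 6.1, the Bombieri–Dwork conjecture would imply Dwork's index conjecture at every prime for all $G$-operators and all $E$-operators.
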